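\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\E}{{\mathcal{E}}}
\newcommand{\Lax}{{\mathcal{L}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\V}{{\mathcal{V}}}
\newcommand{\Win}{{\mathcal{O}}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

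\begin{document}

\title{Orbital stability of KP-I multi-lumps in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $N$-lump solutions of the KP-I equation are orbitally stable for every $N$, both in $L^2(\R^2)$ and in the energy space. When the velocities are distinct, the $L^2$ distance to the manifold of $N$-lumps never exceeds a fixed multiple of its initial value, wherever the lumps are placed. Stability survives when velocities coalesce. Earlier results concern a single lump in the energy space. The proof rests on a sharp bound for the eigenvalues of the nonstationary Schr\"odinger operator with an $L^2$ potential, for which we describe the optimizers and the optimizing sequences.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

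The equation
\begin{equation}\label{KP}\tag{KP-I}
u_t+u_{xxx}+6uu_x=3\partial_x^{-1}u_{yy}
\end{equation}
owes its existence to a question of stability. Kadomtsev and Petviashvili \cite{KP} wished to know whether the Korteweg--de Vries soliton withstands perturbations that vary along its crest. With the sign chosen here, which describes shallow water with strong surface tension, it does not.

The equation has solitary waves of its own, however, and they decay in every direction. These \emph{lumps} were found by Manakov, Zakharov, Bordag, Its, and Matveev \cite{MZBIM}. There is one for each $k$ in the upper half-plane $\C^+$:
\begin{equation}\label{lump}
u(t,x,y)=2\partial_x^2\log\Bigl[\,|x-2ky+12k^2t|^2+\tfrac1{(2\Im k)^2}\Bigr].
\end{equation}
Its velocity is $(12|k|^2,12\Re k)$, so different parameters give different velocities. There are also exact solutions in which any number of lumps collide and emerge intact. We write $z=(x,y)$.

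\begin{definition}[Multi-lumps]\label{D:lump}
Given distinct $k_1,\ldots,k_N\in\C^+$ and points $z_1,\ldots,z_N\in\R^2$, put $Z_a=x-x_a-2k_a(y-y_a)$. The associated \emph{$N$-lump} is
\begin{equation}\label{Q}
Q_{\vec k,\vec z}=2\partial_x^2\log\det A,\qtq{where}
A_{ab}=\int_0^\infty (Z_a+s)(\bar Z_b+s)\,e^{i(k_a-\bar k_b)s}\,ds.
\end{equation}
It becomes a solution of \eqref{KP} when each $z_a$ moves with velocity $(12|k_a|^2,12\Re k_a)$.
\end{definition}

That such Gram determinants solve \eqref{KP} is classical \cite{MatS}. The original formulae \cite{MZBIM,SA} differ from \eqref{Q} by constant shifts of the points $z_a$. Letting parameters $k_a$ coalesce produces further rational solutions, including bound states and lumps that scatter anomalously \cite{AV,GPS}.

Our subject is the stability of these solutions. The mass and energy are
$$
M(u)=\int u^2\,dz\qtq{and}H(u)=\int\tfrac12u_x^2+\tfrac32(\partial_x^{-1}u_y)^2-u^3\,dz,
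$$
and the energy space $\E$ consists of the real $u$ for which $u$, $u_x$, and $\partial_x^{-1}u_y$ lie in $L^2$. Let $\E^\infty$ denote the space of $u$ with $\partial_x^ju\in\E$ for all $j\geq0$. Ionescu, Kenig, and Tataru \cite[Theorem~1.1]{IKT} proved that data in $\E^\infty$ lead to unique solutions in $C(\R;\E^\infty)$, that the solution map extends continuously from $\E$ to $C([-T,T];\E)$ for every $T$, and that $M$ and $H$ are conserved. By a \emph{solution} we always mean one given by this extension.

\begin{theorem}\label{T:main}
Given $N\geq1$ and distinct $k_1,\ldots,k_N\in\C^+$, there is a constant $C$ so that every solution of \eqref{KP} obeys
\begin{equation}\label{main}
\sup_{t\in\R}\ \inf_{\vec z}\ \|u(t)-Q_{\vec k,\vec z}\|_{L^2}\leq C\inf_{\vec z}\ \|u(0)-Q_{\vec k,\vec z}\|_{L^2}.
\end{equation}
\end{theorem}

The lumps may be far apart, overlapping, or headed for a collision. The linear dependence on the initial distance is evidently optimal. As the constant does not involve the energy, the bound passes to $L^2$ limits of solutions.

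We can also allow the parameters to coalesce. For any $\vec k\in(\C^+)^N$, let $\M_\eps(\vec k)$ be the set of all $N$-lumps $Q_{\vec k',\vec z}$ with $|\vec k'-\vec k|<\eps$.

\begin{theorem}\label{T:deg}
Let $k_1,\ldots,k_N\in\C^+$, with repetitions allowed. To each $\eps>0$ there corresponds a $\delta>0$ so that every solution of \eqref{KP} obeys
$$
\dist_{L^2}\bigl(u(0),\M_\delta(\vec k)\bigr)<\delta\ \implies\ \sup_{t\in\R}\ \dist_{L^2}\bigl(u(t),\M_\eps(\vec k)\bigr)<\eps.
$$
\end{theorem}

Here we obtain no rate, and we let the parameters move slightly. Both theorems can afterwards be lifted to the energy space.

\begin{corollary}\label{C:energy}
Theorem~\ref{T:deg} holds with $\E$ in place of $L^2$. So does Theorem~\ref{T:main}, provided the right-hand side of \eqref{main} is sufficiently small, depending on $\vec k$.
\end{corollary}

Previous work on this problem concerns $N=1$. De Bouard and Saut constructed ground states and proved that the set of them is stable in $\E$; see \cite{dBS2,dBS}. It was long unclear whether \eqref{lump} belongs to that set. Liu and Wei \cite{LW} proved that the lump is nondegenerate, has Morse index one, and is orbitally stable in $\E$. Liu, Wei, and Yang \cite{LWY} then showed that it is the unique ground state. We know of no earlier stability theorem for $N\geq2$ in any topology, nor of one in $L^2$ for a single lump.

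The methods that succeed for multisolitons on the line meet serious obstacles here. Maddocks and Sachs \cite{MS} use one more polynomial conservation law for each additional soliton. The higher laws of \eqref{KP} contain ever more factors of $\partial_x^{-1}$, and it is problematic even to give them a meaning \cite{MST}. Martel, Merle, and Tsai \cite{MMT} rely on the almost monotonicity of the mass on one side of a moving point. But the group velocities $(c_1,c_2)$ of \eqref{KP} fill the region $12c_1\leq c_2^2$, so radiation crosses every moving line in both directions. Inverse scattering \cite{FA,Zhou} has yielded large-time asymptotics for small, localized data, which contain no lumps \cite{DLP}. For large data, virial identities give decay in certain regions away from the lumps \cite{MMPP}.

We build instead on an idea of Killip and Vi\c{s}an \cite{KV}. They characterized KdV multisolitons as the minimizers of a \emph{single} conserved quantity, the constraint being that a perturbation determinant vanish at prescribed points. They then showed that minimizing sequences break into widely separated `molecules', each of which takes over some of the zeros. Badreddine, Killip, and Vi\c{s}an \cite{BKV} have since proved uniform orbital stability for the Benjamin--Ono equation.

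The Lax operator of \eqref{KP} is the nonstationary Schr\"odinger operator
$$
\Lax_u=i\partial_y+\partial_x^2+u.
$$
We call $k\in\C^+$ an \emph{eigenvalue} of $u\in L^2(\R^2)$ if $\Lax_u\psi=0$ has a nonzero solution of the form
\begin{equation}\label{ev}
\psi=e^{ikx-ik^2y}\mu\qtq{with}\mu\in L^4(\R^2).
\end{equation}
The link between such solutions and lumps goes back to Fokas and Ablowitz \cite{FA}. Locally, the eigenvalues are the zeros of a perturbation determinant, and this gives them multiplicities. In any list of eigenvalues, each may be repeated up to its multiplicity. Our variational problem is to minimize the mass when $N$ eigenvalues are prescribed.

\begin{theorem}[Variational characterization of multi-lumps]\label{T:char}
If $u\in L^2(\R^2)$ is real and has eigenvalues $k_1,\ldots,k_N$, then
\begin{equation}\label{LT}
M(u)\geq16\pi\sum_{j=1}^N\Im k_j.
\end{equation}
Equality holds if and only if $u$ is an $L^2$ limit of $N$-lumps whose parameters converge to $\vec k$, and then $u$ is a rational function. If the $k_j$ are distinct, equality holds only for $u=Q_{\vec k,\vec z}$, and in general
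\begin{equation}\label{deficit}
\inf_{\vec z}\|u-Q_{\vec k,\vec z}\|_{L^2}^2\leq C\Bigl[M(u)-16\pi\sum_{j=1}^N\Im k_j\Bigr].
\end{equation}
The constant is uniform on compact sets of $N$-tuples with distinct entries.
\end{theorem}

The tools of \cite{KV} do not carry over to this problem. The eigenvalue problem is not selfadjoint. The optimizers are not integrable, so we cannot identify them through the scattering theory of rapidly decaying potentials. Moreover, at large scales the equation for $\mu$ resembles $\bar\partial\mu=u\mu$, for which $L^2$ is critical. A potential that spreads out therefore does not become a small perturbation.

We proceed by removing the eigenvalues with binary Darboux transformations \cite{MatS}. Each removal lowers the mass by exactly $16\pi\Im k_j$, which gives \eqref{LT} in the manner of the proof of a sharp Lieb--Thirring inequality by Benguria and Loss \cite{BL}. A near-optimizer is thus obtained by adding $N$ lumps to a potential that is small in $L^2$. Related transformations underlie the stability theorems \cite{MV,MP} and the work of Koch and Tataru \cite{KT}, which covers multiple eigenvalues for the cubic NLS.

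To show that no mass is lost by spreading, we count the lumps with a winding number. (An integer charge of this kind was attached to the rational solutions by Ablowitz and Villarroel \cite{AV}.) We then derive \eqref{deficit} from compactness and a second variation, following the scheme of Bianchi and Egnell \cite{BE}.

Section~\ref{S:ev} develops the theory of eigenvalues and shows that they are conserved. In Section~\ref{S:Darboux} we add and remove lumps, and prove \eqref{LT}. Section~\ref{S:local} describes near-optimizers on bounded sets. These local descriptions are assembled in Section~\ref{S:CC}, where the proof of Theorem~\ref{T:char} is completed. Theorems~\ref{T:main} and~\ref{T:deg} are proved in Section~\ref{S:OS}, and Corollary~\ref{C:energy} in Section~\ref{S:E}.

\subsection*{Notation}
We write $\|\cdot\|$ for the norm of $L^2(\R^2)$ and $\check u(z)=u(-z)$. Potentials are real unless we say otherwise. Transposes and gradients refer to the bilinear pairing $\int fg$. For $k\in\C^+$ we set
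$$
e_k(z)=e^{ikx-ik^2y}\qtq{and}\zeta_k(z)=x-2ky,
$$
so that $\partial_ke_k=i\zeta_ke_k$. Note that $|\zeta_k|\approx|z|$ and that $\zeta_k$ has winding number $-1$ about the origin. The class $S^d$ consists of the smooth $f$ with $|\partial^\alpha f|\lesssim_\alpha\jb z^{d-|\alpha|}$. The notation $f=g+S^d$ means that $f-g$ obeys these bounds outside a compact set. Finally,
$$
\V=\{p_x:\ p\in C_c^\infty(\R^2;\R)\},
$$
which is dense in real $L^2$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Eigenvalues and perturbation determinants}\label{S:ev}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We need three facts about eigenvalues: they are shared among the well-separated pieces of a potential, they are generically simple, and they are conserved. All three rest on the free Green's function, with which we begin.

The equation $\Lax_u(e_k\mu)=0$ reads $L_k\mu=u\mu$, where
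$$
L_k=-i\partial_y-\partial_x^2-2ik\partial_x\qtq{has symbol}\ell=\eta+\xi^2+2k\xi.
$$
As $\ell$ vanishes only at the origin, every tempered distribution annihilated by $L_k$ is a polynomial. We use $G_k$ to denote both the multiplier $1/\ell$ and its convolution kernel. Integrating in $\eta$ gives
\begin{equation}\label{kernel}
\mathcal G_k(z):=e_k(z)G_k(z)=
\begin{cases}
\ \ \frac i{2\pi}\int_{-\infty}^0e_{k+\xi}(z)\,d\xi&\text{if }y>0,\\[1mm]
-\frac i{2\pi}\int_0^\infty e_{k+\xi}(z)\,d\xi&\text{if }y<0,
\end{cases}
\end{equation}
and hence
\begin{equation}\label{dk}
\partial_k\mathcal G_k=\tfrac i{2\pi}e_k.
\end{equation}
By Plancherel, $\|G_k(\cdot,y)\|_{L^2_x}^2=(8\pi|y|\Im k)^{-1}$. Young's inequality in $x$ and the Hardy--Littlewood--Sobolev inequality in $y$ then yield
\begin{equation}\label{Gbound}
\|G_k\|_{L^{4/3}\to L^4}\lesssim(\Im k)^{-1/2}.
\end{equation}

To control integrals along horizontal lines, we also use the norm
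$$
\|f\|_Y=\|f\|_{L^4}+\esssup_{(x,y)}\|f(\cdot,y)\|_{L^2(x,x+1)}.
$$

\begin{lemma}\label{L:G}
We have $G_k=G_k^\flat+G_k^\sharp$, where both terms are holomorphic in $k$ and have the following properties, locally uniformly in $k$.
\begin{enumerate}
\item[(i)] The kernel $G_k^\flat$ is smooth and $G_k^\flat=(2\pi\zeta_k)^{-1}+S^{-2}$.
\item[(ii)] The operator $G_k^\sharp$ preserves Schwartz space and maps $\jb z^aL^{4/3}$ to $\jb z^aY$ for $a=0,1,2$.
\end{enumerate}
Moreover, the map $(v,\mu)\mapsto G_k(v\mu)$ from $L^2\times L^4$ to $L^4$ is compact in each variable separately.
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(\R^2)$ equal to one near the origin, and let $G_k^\flat$ and $G_k^\sharp$ have symbols $\chi/\ell$ and $(1-\chi)/\ell$.

The multiplier $(\eta+2k\xi)^{-1}$ has kernel $(2\pi\zeta_k)^{-1}$. Inserting $\chi$ changes this kernel near infinity only by a rapidly decaying function. The derivatives of order $n$ of $\chi/\ell-\chi/(\eta+2k\xi)$ are $O(|(\xi,\eta)|^{-n})$, so the kernel of this difference lies in $S^{-2}$. This proves (i).

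Since $|\xi|+|\eta+\xi^2|\lesssim|\ell|$, the symbol of $G_k^\sharp$ and all its derivatives are $O(\jb\ell^{-1})$. For $b>\frac12$, the multiplier $\jb{\eta+\xi^2}^{-b}$ maps $L^2$ to $L^6\cap L^\infty_yL^2_x$, by the Strichartz inequality; see \cite[\S2.6]{Tao}. By interpolation, it maps $L^2$ to $L^4$ for $b>\frac38$. Writing $\jb\ell^{-1}=\jb\ell^{-3/5}\jb\ell^{-2/5}$, we see that every multiplier of size $O(\jb\ell^{-1})$ maps $L^{4/3}$ to $Y$. This applies to $G_k^\sharp$ and to its iterated commutators with $x$ and $y$, which proves (ii).

The $L^{4/3}\to L^4$ bound only requires the factor $\jb\ell^{-4/5}$, and
\begin{equation}\label{gain}
\jb\ell\gtrsim\jb{(\xi,\eta)}^{1/2}.
\end{equation}
Thus $G_k$ is a norm limit of convolutions with kernels in $S^{-1}$. If $g_n\rightharpoonup0$ in $L^{4/3}$ with supports in a fixed ball, then such convolutions of $g_n$ tend to zero pointwise and are dominated by a multiple of $\jb z^{-1}\in L^4$. Compactness follows on approximating the fixed factor by elements of $C_c^\infty$.
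\end{proof}

For complex $u\in L^2$, put
$$
T(k;u)=1-G_ku\qtq{acting on}L^4.
$$
The eigenvalues of $u$ are the points at which $T(k;u)$ has a kernel. This operator is a compact perturbation of the identity, it is holomorphic in $(k,u)$, and by \eqref{Gbound} it is invertible when $\Im k$ is large. The eigenvalues therefore form a discrete set.

Given $(\kappa,u_0)$, choose $F$ of finite rank so that $T(\kappa;u_0)+F$ is invertible. The perturbation determinant
$$
\Delta(k;u)=\det\bigl[(T(k;u)+F)^{-1}T(k;u)\bigr]
$$
is holomorphic near $(\kappa,u_0)$ and vanishes exactly at eigenvalues. The \emph{multiplicity} of an eigenvalue is the order of this zero in $k$.

We shall use the following results of Gohberg and Sigal \cite{GS}, which hold for all holomorphic families of this kind. Multiplicities do not depend on $F$, and they add when families are multiplied. If $\|T^{-1}(\tilde T-T)\|<1$ on a circle, then $T$ and $\tilde T$ have the same number of eigenvalues inside it (the operator Rouch\'e theorem).

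A \emph{window} for $u$ is a finite union $\Win$ of open discs, with disjoint closures in $\C^+$, whose boundary contains no eigenvalue of $u$. The number of eigenvalues in $\Win$ is constant on an $L^2$ neighborhood of $u$. By the argument principle, the sums of their powers are holomorphic there.

For a derivative $\partial$ in $k$ or $u$, we have
\begin{equation}\label{dlog}
\partial\log\Delta=\tr\bigl\{[T^{-1}-(T+F)^{-1}]\,\partial T\bigr\},
\end{equation}
where the operator in square brackets has finite rank. At a simple eigenvalue $\kappa$, the inverse $T^{-1}$ has a simple pole with residue $\mu\otimes u\mu^*$, where $\mu$ and $\mu^*$ span the $L^4$ solutions of
$$
\mu=G_\kappa(u\mu)\qtq{and}\mu^*=G_\kappa^t(u\mu^*).
$$
Note that $\mu^*(-z)$ is an eigenfunction for $\check u$. Taking residues in \eqref{dlog} gives
\begin{equation}\label{grad}
\nabla\kappa=\mu\mu^*.
\end{equation}

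We say that sequences $z_n^1,\ldots,z_n^J$ \emph{separate} if $|z_n^i-z_n^{i'}|\to\infty$ whenever $i\neq i'$.

\begin{lemma}[Decoupling]\label{L:dec}
Suppose that $u_n-\sum_{i=1}^JU^i(\cdot-z_n^i)\to0$ in $L^2$ and that the $z_n^i$ separate. Let $\Win$ be a window for every $U^i$. Then for large $n$, the operators $T(k;u_n)^{-1}$ are uniformly bounded on $\partial\Win$, and $u_n$ has as many eigenvalues in $\Win$ as all the $U^i$ together.
\end{lemma}

\begin{proof}
Write $U_n^i=U^i(\cdot-z_n^i)$. The operator $G_kU^{i'}$ is compact, and multiplication by translates of $U^i$ escaping to infinity tends strongly to zero from $L^4$ to $L^{4/3}$. Hence $G_kU_n^iG_kU_n^{i'}\to0$ in norm if $i\neq i'$. It follows that
$$
T(k;u_n)-\prod_iT(k;U_n^i)\to0
$$
in norm, and by equicontinuity in $k$ this is uniform on $\partial\Win$. The inverse of the product is uniformly bounded there, so the operator Rouch\'e theorem applies.
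\end{proof}

If $q\in\V$, then \eqref{gain} and a bootstrap show that its eigenfunctions are smooth. Lemma~\ref{L:G} then gives
\begin{equation}\label{mu asymp}
\mu=\frac{\int q\mu}{2\pi\zeta_\kappa}+S^{-2}\qtq{and}\mu^*=-\frac{\int q\mu^*}{2\pi\zeta_\kappa}+S^{-2}.
\end{equation}

\begin{lemma}[Generic simplicity]\label{L:gen}
Let $\Win$ be a window for $q_0\in\V$, and equip $\V$ with any norm that dominates the $L^2$ norm. Then $q_0$ is a limit of potentials $q\in\V$ whose eigenvalues in $\Win$ are simple. At any simple eigenvalue of a potential $q\in\V$, both integrals in \eqref{mu asymp} are nonzero.
\end{lemma}

\begin{proof}
Let $\kappa$ be an eigenvalue of $q\in\V$ of multiplicity $n$, and let $D$ be an open square containing the support of $q$. We have
$$
T(k;q)=(1-1_DG_kq)(1-1_{D^c}G_kq),
$$
and the second factor is invertible. Conjugating the first by $e_k$, we may therefore compute multiplicities using $T(k)=1-\mathcal G_kq$ on $L^4(D)$. By \eqref{dk},
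$$
T'(k)=-\tfrac i{2\pi}\,e_k\otimes qe_k^{-1}
$$
has rank one. Hence so does $(T^{-1})'=-T^{-1}T'T^{-1}$.

Let $R\,(k-\kappa)^{-r}$ be the leading term of $T^{-1}$ at $\kappa$. By the preceding remark, $R$ has rank one. As $T(\kappa)R=RT(\kappa)=0$, we have $R=e_\kappa\mu\otimes qe_\kappa^{-1}\mu^*$ for some eigenfunction $\mu$ and transposed eigenfunction $\mu^*$.

If $r=1$, then comparing the double poles in the formula for $(T^{-1})'$ gives $R=RT'(\kappa)R$. Thus $\tr\{RT'(\kappa)\}=1$, and by \eqref{dlog},
\begin{equation}\label{n=1}
n=\tr\{RT'(\kappa)\}=1\qtq{and}-\tfrac i{2\pi}\int q\mu\int q\mu^*=1.
\end{equation}
This proves the last assertion of the lemma.

We claim next that, whatever the value of $r$, there is $g\in\V$ supported in $D$ with $\int g\mu\mu^*\neq0$. Put $\psi=e_\kappa\mu$ and consider the entire function $P(k)=\int e_k^{-1}q\psi$. If $P\equiv0$, then \eqref{dk} shows that $T(k)\psi=0$ for every $k$, which is impossible. On a horizontal line above the support of $q$, formula \eqref{kernel} gives
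$$
\psi=\tfrac i{2\pi}\int_{-\infty}^0e_{\kappa+\xi}\,P(\kappa+\xi)\,d\xi,
$$
and there is a similar formula below the support. On such lines $\mu$ is therefore nonzero, real-analytic, and square integrable. By reflection, the same is true of $\mu^*$. The product $\mu\mu^*$ is thus nonconstant on every segment of such a line, and the claim follows.

Now take a small open ball about $q_0$ in $\V$, and choose $q$ in it with the largest possible number of distinct eigenvalues in $\Win$. Let $\kappa$ be one of them and let $g$ be as in the claim. For small real $s$, the eigenvalue $\kappa$ cannot split when $q$ is replaced by $q+sg$. So $\Delta(k;q+sg)$ is $(k-\kappa(s))^n$ times a nonvanishing function, with $\kappa(s)$ analytic. Consequently, $\partial_s\log\Delta|_{s=0}$ has at most a simple pole at $\kappa$. By \eqref{dlog}, however, its coefficient of $(k-\kappa)^{-r}$ is $-\int g\mu\mu^*\neq0$. Hence $r=1$, and \eqref{n=1} shows that $\kappa$ is simple.
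\end{proof}

In particular, any $u\in L^2$ with eigenvalues $k_1,\ldots,k_N$ is an $L^2$ limit of potentials in $\V$ having $N$ simple eigenvalues that converge to $k_1,\ldots,k_N$.

\begin{prop}\label{P:cons}
The eigenvalues of a solution of \eqref{KP}, and their multiplicities, do not depend on time.
\end{prop}

\begin{proof}
It suffices to argue near a fixed time $t_0$. Let $\Win$ be a window for $u(t_0)$, let $n\geq1$, and let $\Sigma(q)$ be the sum of the $n$th powers of the eigenvalues of $q$ in $\Win$. On a small $L^2$ ball $\mathcal B$ about $u(t_0)$, this function is analytic with bounded gradient. We must show that $\Sigma(u(t))$ is constant near $t_0$.

For $q=p_x$, the vector field of \eqref{KP} is $X(q)=-q_{xxx}-6qq_x+3p_{yy}$. It satisfies the Lax identity
$$
X(q)=[B,\Lax_q]\qtq{with}B=-4\partial_x^3-6q\partial_x-3q_x+3ip_y.
$$
Let $\kappa$ be a simple eigenvalue of $q\in\V$, and put $\psi=e_\kappa\mu$ and $\psi^*=e_\kappa^{-1}\mu^*$. Then $\Lax_q\psi=0$ and $\Lax_q^t\psi^*=0$, so
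$$
\int\mu\mu^*X(q)=-\int\psi^*\Lax_qB\psi=0.
$$
There is no boundary term, because $\mu^*$ and $e_\kappa^{-1}B\psi$ belong to $S^{-1}$. We now use \eqref{grad} and Lemma~\ref{L:gen}, with the norm $\|p\|_{H^4}$. By density,
\begin{equation}\label{dSigma}
\int\nabla\Sigma(q)\,X(q)=0\qtq{whenever}q=p_x\in\mathcal B\text{ and }p\in H^4.
\end{equation}

Let $v$ be an $\E^\infty$ solution that stays in $\mathcal B$ on a compact interval $I$. Let $\Pi_\eps$ be the Fourier projection onto $\{\eps<|\xi|<\eps^{-1},\ |\eta|<\eps^{-1}\}$. For small $\eps$, \eqref{dSigma} applies to $v^\eps=\Pi_\eps v$. As $\E\hookrightarrow L^4$ (see \cite{dBS}),
$$
\partial_tv^\eps-X(v^\eps)=3\partial_x\bigl[(v^\eps)^2-\Pi_\eps(v^2)\bigr]\to0\qtq{in}C(I;L^2).
$$
Thus $\Sigma(v(t))$ is constant on $I$. Approximating $u$ by such solutions completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
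\section{Adding and removing lumps}\label{S:Darboux}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The algebra of the binary Darboux transformation is classical. Our task here is to determine its effect on the mass, which is governed by the behavior of solutions at infinity.

Let $u\in S^{-2}$. A smooth solution of $\Lax_u\psi=0$ has \emph{type} $(\kappa,d)\in\C^+\times\Z$ if
$$
e_\kappa^{-1}\psi=c\,\zeta_\kappa^d+S^{d-1}\qtq{for some}c\neq0.
$$
We write $\psi^\dagger(z)=\overline{\psi(-z)}$. This operation takes solutions for $u$ to solutions for $\check u$.

\begin{lemma}\label{L:Darboux}
Let $u\in S^{-2}$ and let $\psi$ be a solution of type $(\kappa,d)$. Put
$$
\Omega=\int_x^\infty|\psi|^2\,dx',\qquad h=\frac{|\psi|^2}\Omega,\qquad\tilde u=u+2\partial_x^2\log\Omega=u-2h_x.
$$
Then $\tilde u\in S^{-2}$ and
\begin{equation}\label{mass step}
M(\tilde u)=M(u)+16\pi d\Im\kappa.
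\end{equation}
The function $(\psi/\Omega)^\dagger$ is a solution of type $(\kappa,-d)$ for the potential $\tilde u(-z)$. If $\phi$ is a solution for $u$ of type $(\kappa',d')\neq(\kappa,d)$, then
$$
\tilde\phi=\phi-\frac\psi\Omega\int_x^\infty\phi\bar\psi\,dx'
$$
is a solution for $\tilde u$. Its type is $(\kappa',d')$ if $\kappa'\neq\kappa$, and $(\kappa,d'-1)$ if $\kappa'=\kappa$.
\end{lemma}

\begin{proof}
Put $\theta=\psi/\Omega$ and $\Phi=\int_x^\infty\phi\bar\psi$. Then $\Phi_x=-\phi\bar\psi$ and $i\Phi_y+\Phi_{xx}=-2\phi\bar\psi_x$, whence
$$
\Lax_u(\Phi\theta)=\Phi\Lax_u\theta-2h_x\phi.
$$
Taking $\phi=\psi$ shows that $\Lax_{\tilde u}\theta=0$. The general case then gives $\Lax_{\tilde u}\tilde\phi=0$.

Near infinity, define
$$
K=-i\psi_x/\psi=\kappa-id/\zeta_\kappa+S^{-2},
$$
and define $K'$ in the same way from $\phi$. We have
$$
\Phi=e_{\kappa'}\bar e_\kappa\int_0^\infty e^{i(\kappa'-\bar\kappa)s}a(x+s,y)\,ds\qtq{with}a=\frac{\phi\bar\psi}{e_{\kappa'}\bar e_\kappa}\in S^{d+d'}.
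$$
Two integrations by parts give $\Phi/(\phi\bar\psi)=i(K'-\bar K)^{-1}+S^{-2}$. Consequently,
$$
h=2\Im K+S^{-2}\qtq{and}\frac{\tilde\phi}\phi=\frac{K'-K}{K'-\bar K}+S^{-2}.
$$
Together with $\theta=h/\bar\psi$, these formulae prove every claim except \eqref{mass step}.

The function $\chi=\psi/\sqrt\Omega$ satisfies $|\chi|^2=h$. Using $\Omega_y=2\Im(\bar\psi\psi_x)$, we find
$$
i\chi_y+\chi_{xx}+\bigl(u-h_x+\tfrac14h^2\bigr)\chi=0.
$$
Multiply by $2\bar\chi_x$ and take real parts. Since $u^2-\tilde u^2=4(u-h_x)h_x$, the result is that $\frac14(u^2-\tilde u^2)\,dx\wedge dy$ is the exterior derivative of
$$
\alpha=\Im(\bar\chi\chi_x)\,dx+\bigl[\Im(\bar\chi\chi_y)-|\chi_x|^2-\tfrac1{12}h^3\bigr]dy.
$$
Up to errors $O(|z|^{-2})$, we have $\Im(\bar\chi\chi_x)=h\Re K$, $\Im(\bar\chi\chi_y)=-h\Re(K^2)$, and $|\chi_x|^2=h(\Re K)^2$. To the same accuracy,
$$
\alpha=\Im\bigl[K^2dx-\tfrac43K^3dy\bigr]=\Im\Bigl[\kappa^2dx-\tfrac43\kappa^3dy-2i\kappa d\,\frac{dx-2\kappa\,dy}{\zeta_\kappa}\Bigr].
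$$
As $\zeta_\kappa$ has winding number $-1$, the integral of $\alpha$ over a large circle tends to $-4\pi d\Im\kappa$. Stokes' theorem now gives \eqref{mass step}.
\end{proof}

Let $\psi=(\psi_1,\ldots,\psi_N)$ be a column of solutions for $u$ with pairwise distinct types $(\kappa_a,d_a)$. We define
\begin{equation}\label{Nfold}
u[\psi]=u+2\partial_x^2\log\det\Omega,\qtq{where}\Omega_{ab}=\int_x^\infty\psi_a\bar\psi_b\,dx'.
\end{equation}
This depends only on the span of the $\psi_a$, and we use the notation for any basis of that span.

Applying the lemma with $\psi_1$ leaves $N-1$ solutions, again of pairwise distinct types. Differentiation in $x$ shows that their Gram matrix is the Schur complement $\Omega_{ab}-\Omega_{a1}\Omega_{1b}/\Omega_{11}$. Thus $\Omega$ is positive definite and $u[\psi]$ is the result of $N$ applications of the lemma. If $\kappa$ occurs $r_\kappa$ times among the $\kappa_a$, we obtain
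\begin{equation}\label{mass}
M(u[\psi])=M(u)+16\pi\sum_\kappa n_\kappa\Im\kappa,\qtq{where}n_\kappa=\sum_{\kappa_a=\kappa}d_a-\binom{r_\kappa}2.
\end{equation}
Put $\theta=\Omega^{-1}\psi$. The $N$ steps take a further solution $\phi$ to
\begin{equation}\label{tilde phi}
\tilde\phi=\phi-\sum_b\theta_b\int_x^\infty\phi\bar\psi_b\,dx'.
\end{equation}

Suppose that the $\kappa_a$ are distinct. By the Schur complement formula, $\theta_a$ and $(\Omega^{-1})_{aa}$ are the functions $\psi/\Omega$ and $1/\Omega$ of the final step when $\psi_a$ is used last. Hence $\theta_a^\dagger$ is a solution of type $(\kappa_a,-d_a)$ for $q(z):=u[\psi](-z)$, and $\Omega^{-1}\to0$ as $x\to-\infty$. Since $\partial_x(\Omega^{-1})_{ab}=\theta_a\bar\theta_b$, the Gram matrix of $\theta^\dagger$ is the complex conjugate of $\Omega^{-1}(-z)$. This yields the inversion formula
\begin{equation}\label{inverse}
\check u=q[\theta^\dagger].
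\end{equation}

\begin{corollary}\label{C:add}
{\upshape(i)} If $u\in\V$ has simple eigenvalues $k_1,\ldots,k_N$, then $u=q[\psi]$, where $q\in S^{-2}$, each $\psi_j$ is a solution for $q$ of type $(k_j,1)$, and
\begin{equation}\label{small q}
M(q)=M(u)-16\pi\sum\Im k_j.
\end{equation}
{\upshape(ii)} The inequality \eqref{LT} holds.

\noindent{\upshape(iii)} The $N$-lump $Q_{\vec k,\vec z}$ has mass $16\pi\sum\Im k_j$. Its eigenvalues are precisely $k_1,\ldots,k_N$, and they are simple.
\end{corollary}

\begin{proof}
By \eqref{mu asymp} and Lemma~\ref{L:gen}, the functions $e_{k_j}(z)\mu_j^*(-z)$ are solutions for $\check u$ of type $(k_j,-1)$. Applying \eqref{mass} and \eqref{inverse} to $\check u$ gives (i). As $M(q)\geq0$, part (ii) follows by approximation.

By Definition~\ref{D:lump}, $Q_{\vec k,\vec z}=0[Z_1e_{k_1},\ldots,Z_Ne_{k_N}]$, so \eqref{mass} gives its mass. The transform \eqref{tilde phi} of $e_{k_j}$ has type $(k_j,-1)$, so $k_j$ is an eigenvalue. By \eqref{LT}, there is no room for further eigenvalues or for higher multiplicity.
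\end{proof}

We end this section with two bounds that do not depend on the positions of the lumps.

\begin{lemma}\label{L:Q}
For $\vec k$ and $\vec k'$ near a fixed $N$-tuple with distinct entries, and all $\vec z$,
$$
\|Q_{\vec k,\vec z}\|_{L^\infty}\lesssim1\qtq{and}\|Q_{\vec k,\vec z}-Q_{\vec k',\vec z}\|\lesssim|\vec k-\vec k'|.
$$
\end{lemma}

\begin{proof}
Regard $Z_1,\ldots,Z_N$ as independent variables on the Riemann sphere. The function
\begin{equation}\label{normalized}
\det A\big/\textstyle\prod_a(1+|Z_a|^2)
\end{equation}
is the Gram determinant of the linearly independent functions $\jb{Z_a}^{-1}(Z_a+s)e^{ik_as}$. It is smooth and positive on the product of spheres, and smooth in $\vec k$.

The derivative $\partial_x$ acts as the smooth vector field $\sum(\partial_{Z_a}+\partial_{\bar Z_a})$, which vanishes to second order at $(\infty,\ldots,\infty)$. The function $\partial_x^2\log(1+|Z_a|^2)$ is also smooth and vanishes to second order there. Hence the same is true of $Q$, which gives the first bound. At fixed $z$ and $\vec z$, we have $|\partial_{k_a}Z_a|\lesssim|Z_a|$. Therefore $|\nabla_{\vec k}\,Q_{\vec k,\vec z}|\lesssim\sum_a\jb{z-z_a}^{-2}$, which gives the second.
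\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Local structure of near-optimizers}\label{S:local}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

When \eqref{LT} is nearly saturated, the potential $q$ in Corollary~\ref{C:add} is small in $L^2$. We wish to conclude that $u$ looks like a multi-lump near every point. Since we have no uniform control on the decay of $q$, we normalize the Jost solutions at a finite point rather than at infinity. Throughout this section, $k$ and the $k_j$ range over a fixed compact subset of $\C^+$.

\begin{lemma}\label{L:Jost}
Suppose that $\delta=\|q\|$ is sufficiently small.

\noindent{\upshape(i)} The solutions of $L_km=qm$ in $\jb zL^4$ are the multiples of one function $m(z,k;q)$. It depends analytically on $(k,q)$, is holomorphic in $k$, and obeys
$$
\|\jb z^{-1}(m-1)\|_Y+\|\jb z^{-1}\partial_km\|_Y\lesssim\delta.
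$$
{\upshape(ii)} The functions $\phi=e_km$ and $\partial_k\phi$ form a basis for the solutions of $\Lax_q\psi=0$ in $e_k\jb z^2L^4$.
\end{lemma}

\begin{proof}
Consider the kernels
$$
\mathcal K_1(z,z')=G_k^\flat(z-z')-G_k^\flat(-z'),\qquad\mathcal K_2(z,z')=\mathcal K_1(z,z')-\zeta_k(z)(\partial_xG_k^\flat)(-z').
$$
We claim that
\begin{equation}\label{Ka}
|\mathcal K_a(z,z')|\lesssim\jb z^a\jb{z-z'}^{-1}\jb{z'}^{-a}\qtq{for}a=1,2.
\end{equation}
When $|z|\leq\frac12|z'|$, this follows from Taylor's theorem, because Lemma~\ref{L:G} gives $G_k^\flat\in S^{-1}$ and $(\partial_y+2k\partial_x)G_k^\flat\in S^{-3}$. Otherwise $\jb z\gtrsim\jb{z'}+\jb{z-z'}$, and each term obeys \eqref{Ka} separately.

Convolution with $\jb z^{-1}$ maps $L^{4/3}$ to $L^4\cap L^\infty$. Thus $G^{(a)}=\mathcal K_a+G_k^\sharp$ maps $\jb z^aL^{4/3}$ to $\jb z^aY$. It is a right inverse of $L_k$, since $L_k$ annihilates $1$ and $\zeta_k$.

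For small $\delta$, the operator $1-G^{(a)}q$ is invertible on $\jb z^aL^4$. It maps the solutions of $L_km=qm$ in this space bijectively onto those of $L_km=0$. The latter are polynomials. They are spanned by $1$ when $a=1$, and by $1$ and $\zeta_k$ when $a=2$.

This proves (i), with $m=(1-G^{(1)}q)^{-1}1$; the bound on $\partial_km$ is Cauchy's estimate on a slightly larger set. It also shows that the space in (ii) has dimension two. That space contains $\phi$ and $\partial_k\phi=e_k(i\zeta_km+\partial_km)$. These are independent, since on the unit disc they are close to $e_k$ and $i\zeta_ke_k$.
\end{proof}

Now let $u=q[\psi]$ be as in Corollary~\ref{C:add}(i), with $\delta=\|q\|$ small. For each $w\in\R^2$, put
$$
\phi^w(z,k)=e_k(z)\,m\bigl(z,k;q(w+\cdot)\bigr).
$$
The space $\jb zL^4$ is invariant under translations, so Lemma~\ref{L:Jost}(i) gives
\begin{equation}\label{cocycle}
\phi^w(w'+z,k)=C(w,w';k)\,\phi^{w+w'}(z,k).
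\end{equation}
Here $C$ is nonzero, continuous in $(w,w')$, and holomorphic in $k$. When $|w'|\leq1$, comparing the two sides on the unit disc shows that $C=e_k(w')[1+O(\delta)]$. Moving in unit steps, we obtain in general
\begin{equation}\label{C}
C(w,w';k)=e_k(w')\exp\{O(\delta\jb{w'})\},
\end{equation}
with an exponent that is holomorphic in $k$.

The solution $\psi_j(w+\cdot)$ has type $(k_j,1)$. It lies in $e_{k_j}\jb z^2L^4$ but not in $e_{k_j}\jb zL^4$. By Lemma~\ref{L:Jost}(ii), there is a unique $\Gamma_j(w)\in\C$ for which $\psi_j(w+\cdot)$ is a multiple of $\lambda_j^w(\phi^w)$, where $\lambda_j^w$ acts on functions of $k$ by
$$
\lambda_j^w(f)=-if'(k_j)+\Gamma_j(w)f(k_j).
$$
Thus
\begin{equation}\label{u at w}
u(w+\cdot)=q(w+\cdot)\bigl[\lambda_1^w(\phi^w),\ldots,\lambda_N^w(\phi^w)\bigr].
\end{equation}
Writing $C=C(w,w';\cdot)$, we deduce from \eqref{cocycle} that
\begin{equation}\label{lambda shift}
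\lambda_j^{w+w'}(f)=\lambda_j^w(Cf)/C(k_j).
\end{equation}
In particular, $\Gamma_j$ is continuous. By \eqref{C} and Cauchy's estimate,
\begin{equation}\label{Gamma}
\Gamma_j(w+w')=\Gamma_j(w)-i\,\partial_k\log C(k_j)=\Gamma_j(w)+\zeta_{k_j}(w')+O(\delta\jb{w'}).
\end{equation}

For an exact multi-lump, $\Gamma_j$ is the function $Z_j$ of Definition~\ref{D:lump}. This suggests placing the $j$th lump at a zero of $\Gamma_j$.

\begin{prop}\label{P:local}
Suppose in addition that $\vec k$ lies in a compact set of $N$-tuples with distinct entries. If $\delta$ is small enough, then there is $\vec z$ so that
$$
\sup_{w\in\R^2}\Bigl|\int(u-Q_{\vec k,\vec z})(w+z)\,g(z)\,dz\Bigr|\lesssim\delta\,\|g\|_{C^2}
$$
for all smooth $g$ supported in the unit disc.
\end{prop}

\begin{proof}
By \eqref{Gamma}, $\Gamma_j$ has winding number $-1$ on large circles, so it vanishes at some point $z_j$. Put $Z_j(w)=\zeta_{k_j}(w-z_j)$. Then \eqref{Gamma} gives
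$$
|\Gamma_j(w)-Z_j(w)|\lesssim\delta\jb{Z_j(w)}.
$$
By this and Lemma~\ref{L:Jost}, the functions
$$
\jb{Z_j(w)}^{-1}\lambda_j^w(\phi^w)\qtq{and}\jb{Z_j(w)}^{-1}\bigl(\zeta_{k_j}+Z_j(w)\bigr)e_{k_j}
$$
are bounded in $L^\infty_yL^2_x(\{|y|<1,\ x>-1\})$ and differ there by $O(\delta)$, uniformly in $w$.

On the unit disc, the Gram determinant of the second family is bounded below, as \eqref{normalized} is. The logarithms of the two Gram determinants therefore differ by $O(\delta)$ on that disc. By \eqref{u at w}, $(u-q-Q_{\vec k,\vec z})(w+\cdot)$ is $2\partial_x^2$ of this difference. Integrating by parts completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concentration compactness}\label{S:CC}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now pass from local to global information and finish the proof of Theorem~\ref{T:char}. Fix $\vec k\in(\C^+)^N$, with repetitions allowed. We call a sequence $u_n\in L^2$ \emph{optimizing for $\vec k$} if $u_n$ has eigenvalues $\vec k_n\to\vec k$ and $M(u_n)\to16\pi\sum\Im k_j$.

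\begin{prop}[Molecular decomposition]\label{P:CC}
Every optimizing sequence for $\vec k$ has a subsequence along which
\begin{equation}\label{mol}
u_n-\sum_{i=1}^JU^i(\cdot-z_n^i)\to0\qtq{in}L^2,
\end{equation}
where the $z_n^i$ separate. The complete lists of eigenvalues of $U^1,\ldots,U^J$ partition $\vec k$, and each $U^i$ attains equality in \eqref{LT}.
\end{prop}

By Lemma~\ref{L:gen}, we may assume that $u_n\in\V$ and that the eigenvalues $k_{j,n}$ are simple. The potentials $q_n$ of Corollary~\ref{C:add} then satisfy $\delta_n=\|q_n\|\to0$, so Section~\ref{S:local} applies. We suppress the dependence of $\phi^w$, $\lambda_j^w$, $\Gamma_j$, and $C$ on $n$.

For each distinct value $\kappa$ among the $k_j$, let $I_\kappa=\{j:k_j=\kappa\}$ and $r_\kappa=|I_\kappa|$. We will count the lumps belonging to $\kappa$ by means of the continuous function
$$
W_{\kappa,n}(w)=\det\bigl[\lambda_j^w(k^b)\bigr]_{j\in I_\kappa,\ 0\leq b<r_\kappa}.
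$$
As $|w|\to\infty$ with $n$ fixed, $W_{\kappa,n}/\prod_{j\in I_\kappa}\Gamma_j$ tends to a nonzero Vandermonde determinant. So by \eqref{Gamma},
\begin{equation}\label{winding}
W_{\kappa,n}\text{ has winding number $-r_\kappa$ on all large circles.}
\end{equation}

\begin{lemma}\label{L:limit}
For any points $w_n\in\R^2$, there are a rational function $U$ and integers $n_\kappa\geq0$ so that the following hold along a subsequence.
\begin{enumerate}
\item[(i)] $u_n(w_n+\cdot)\rightharpoonup U$ in $L^2$. Moreover, $U$ is the weak limit of some $N$-lumps with parameters $\vec k_n$.
\item[(ii)] $M(U)=16\pi\sum_\kappa n_\kappa\Im\kappa$.
\item[(iii)] Suitable nonzero multiples of $W_{\kappa,n}(w_n+\cdot)$ converge locally uniformly to a polynomial whose part of top degree is $\zeta_\kappa^{n_\kappa}$.
\item[(iv)] If the $k_j$ are distinct, then every $n_\kappa\leq1$. If in addition every $n_\kappa=1$, then $U=Q_{\vec k,\vec z}$ for some $\vec z$.
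\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\kappa$ and write $r=r_\kappa$. List the nodes $k_{j,n}$, $j\in I_\kappa$, twice each, and consider the $2r$ successive divided differences at these nodes. As functionals on the bounded holomorphic functions on a disc about $\kappa$, they converge in norm to $\frac1{b!}\partial_k^b|_{k=\kappa}$, $0\leq b<2r$.

The functionals $\lambda_j^{w_n}$, $j\in I_\kappa$, are independent linear combinations of these divided differences. Choose a basis $\Lambda_{j,n}$ of their span whose coefficient vectors are orthonormal in $\C^{2r}$. Along a subsequence, the $\Lambda_{j,n}$ converge to independent combinations $\Lambda_j$ of derivatives at $\kappa$. After a further change of basis, independent of $n$, these have distinct orders $d_j<2r$.

The function $f_j=\Lambda_j(e_k)$ solves $\Lax_0f_j=0$. It is $e_\kappa$ times a polynomial whose part of top degree is a multiple of $\zeta_\kappa^{d_j}$, so it has type $(\kappa,d_j)$. Having done this for each $\kappa$, we set
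$$
U=0[f_1,\ldots,f_N]\qtq{and}n_\kappa=\sum_{j\in I_\kappa}d_j-\binom{r_\kappa}2.
$$
Then $U$ is rational, (ii) is \eqref{mass}, and (iv) is immediate.

By Lemma~\ref{L:Jost}, both $\Lambda_{j,n}(\phi^{w_n})$ and $\Lambda_{j,n}(e_k)$ converge to $f_j$ in the space $L^\infty_yL^2_x(\{|y|<R,\ x>-R\})$, for every $R$. Hence both Gram determinants converge locally uniformly to that of the $f_j$, which is positive. By \eqref{u at w}, $u_n(w_n+\cdot)\to U$ as distributions. The same is true of the $N$-lumps $0[\lambda_1^{w_n}(e_k),\ldots,\lambda_N^{w_n}(e_k)]$. Both sequences are bounded in $L^2$, so (i) follows.

Finally, put $C=C(w_n,w;\cdot)$. By \eqref{lambda shift}, $W_{\kappa,n}(w_n+w)$ is a nonzero constant times
$$
\det\bigl[\Lambda_{j,n}(k^bC)\bigr]\prod_{j\in I_\kappa}C(k_{j,n})^{-1}.
$$
By \eqref{C}, this converges locally uniformly in $w$ to $e_\kappa^{-r}\det[(-i\partial_x)^bf_j]$. Up to a constant, the limit is the Wronskian in $x$ of the polynomials $e_\kappa^{-1}f_j$. As the $d_j$ are distinct, its part of top degree is a nonzero multiple of $\zeta_\kappa^{n_\kappa}$.
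\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:CC}]
Let $\mathcal Z_n$ be the zero set of $\prod_\kappa W_{\kappa,n}$, which is nonempty by \eqref{winding}. We select sequences $z_n^i\in\mathcal Z_n$ one at a time, starting with any $z_n^1$. As long as $\mathcal Z_n$ is not contained in a neighborhood of bounded radius about the points already chosen, we pass to a subsequence and add a sequence that separates from all of them.

To each sequence, Lemma~\ref{L:limit} attaches a profile $U^i$ and integers $n_\kappa^i$. One of the limiting polynomials vanishes at the origin, so some $n_\kappa^i\geq1$. Thus $M(U^i)\geq16\pi\min_j\Im k_j$. On the other hand, weak convergence gives
\begin{equation}\label{Pyth}
\Bigl\|u_n-\sum_iU^i(\cdot-z_n^i)\Bigr\|^2=M(u_n)-\sum_iM(U^i)+o(1).
\end{equation}
The selection therefore stops after finitely many steps.

We now choose $R$ so large that the discs of radius $R$ about the $z_n^i$ cover $\mathcal Z_n$, and so that none of the limiting polynomials vanishes for $|w|\geq R$. For large $n$, these discs are disjoint and $W_{\kappa,n}$ has winding number $-n_\kappa^i$ on the boundary of the $i$th one. Comparing with \eqref{winding}, we find
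$$
\sum_in_\kappa^i=r_\kappa,\qtq{and so}\sum_iM(U^i)=16\pi\sum_j\Im k_j.
$$
With \eqref{Pyth}, this proves \eqref{mol}.

By Lemma~\ref{L:dec}, the eigenvalues of the $U^i$ together include $\vec k$. Summing \eqref{LT} over $i$ shows that there are no others and that equality holds for every $i$.
\end{proof}

One consequence is that perturbation theory is uniform along the noncompact manifold of multi-lumps. Let $\Win$ consist of one small disc about each distinct $k_j$.

\begin{corollary}\label{C:unif}
There is $\rho>0$ with the following property. If $Q\in\M_\rho(\vec k)$ and $v$ is complex with $\|v\|<\rho$, then $Q+v$ has $r_\kappa$ eigenvalues in the disc about each $\kappa$, and
\begin{equation}\label{res}
\|T(k;Q+v)^{-1}\|_{L^4\to L^4}\leq\rho^{-1}\qtq{for all}k\in\partial\Win.
\end{equation}
\end{corollary}

\begin{proof}
Any sequence $Q_n\in\M_{1/n}(\vec k)$ is optimizing. By Proposition~\ref{P:CC} and Lemma~\ref{L:dec}, it has a subsequence along which $T(k;Q_n)^{-1}$ is bounded on $\partial\Win$. Hence these inverses are uniformly bounded on $\M_\rho(\vec k)$ for some $\rho$. After reducing $\rho$, the claim follows from \eqref{Gbound}, a Neumann series, and the operator Rouch\'e theorem.
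\end{proof}

The power sums of the eigenvalues in $\Win$ are thus holomorphic and uniformly bounded on these balls. By Cauchy's estimates, their first two derivatives are uniformly bounded for $\|v\|\leq\rho/2$. When the $k_j$ are distinct, the same is true of the individual eigenvalues, which we denote by $\kappa_j(Q+v)$. In that case we define the \emph{deficit}
$$
E(u)=M(u)-16\pi\sum_j\Im\kappa_j(u).
$$
It is nonnegative for real $u$ and vanishes at $Q$, so
\begin{equation}\label{EL}
E(Q)=0\qtq{and}\nabla E(Q)=0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:char}]
The inequality \eqref{LT} is contained in Corollary~\ref{C:add}. Limits of $N$-lumps attain equality, because the mass and the eigenvalues are continuous.

Conversely, suppose that $u$ attains equality. Choose $u_n\to u$ in $L^2$, with $u_n\in\V$ having simple eigenvalues $\vec k_n\to\vec k$, and apply Lemma~\ref{L:limit} with $w_n=0$. Then $u=U$ is rational and is a weak limit of $N$-lumps. Their masses converge to $M(u)$, so the convergence is strong. If the $k_j$ are distinct, then parts (ii) and (iv) of the lemma show that $u=Q_{\vec k,\vec z}$.

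Suppose now that \eqref{deficit} fails. Then there are potentials $u_n$ with eigenvalues $\vec k_n\to\vec k$, where $\vec k$ has distinct entries, so that
$$
\inf_{\vec z}\|u_n-Q_{\vec k_n,\vec z}\|>n\delta_n,\qtq{where}\delta_n^2=M(u_n)-16\pi\sum\Im k_{j,n}.
$$
The left-hand side is $O(1+\delta_n)$, so $\delta_n\to0$. By Lemmas~\ref{L:gen} and~\ref{L:Q}, we may assume that $u_n\in\V$ and that the $k_{j,n}$ are simple.

Let $Q_n$ be the $N$-lump with parameters $\vec k_n$ given by Proposition~\ref{P:local}. Write
$$
u_n=Q_n+d_ng_n\qtq{with}\|g_n\|=1\qtq{and}d_n>n\delta_n.
$$
That proposition shows that
\begin{equation}\label{weak g}
g_n(w_n+\cdot)\rightharpoonup0\qtq{for every sequence}w_n\in\R^2.
\end{equation}
The sequence $Q_n$ is optimizing, so we may assume that it has a decomposition \eqref{mol}. Then $\int Q_ng_n\to0$ by \eqref{weak g}. Since $\delta_n^2=d_n^2+2d_n\int Q_ng_n$, it follows that $d_n\to0$.

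We claim that perturbing in the direction $g_n$ has asymptotically no effect on the eigenvalues:
\begin{equation}\label{frozen}
\kappa_j(Q_n+sg_n)\to k_j\qtq{for each complex $s$ with}|s|<\rho.
\end{equation}
Put $v_n=Q_n+sg_n$. The function $(k-\kappa_j(v_n))\,T(k;v_n)^{-1}$ is holomorphic on the disc about $k_j$. By \eqref{res} and the maximum principle, it is uniformly bounded there. Therefore
\begin{equation}\label{quasi}
|k_j-\kappa_j(v_n)|\,\|f\|_{L^4}\lesssim\|T(k_j;v_n)f\|_{L^4}\qtq{for all}f\in L^4.
\end{equation}
One of the profiles $U^i$ of $Q_n$ has an eigenfunction $\mu$ at $k_j$. With $f=\mu(\cdot-z_n^i)$, the right-hand side of \eqref{quasi} equals
$$
\bigl\|G_{k_j}\bigl([v_n(z_n^i+\cdot)-U^i]\,\mu\bigr)\bigr\|_{L^4}.
$$
The expression in square brackets tends weakly to zero, so \eqref{frozen} follows from the compactness in Lemma~\ref{L:G}.

The functions in \eqref{frozen} are holomorphic in $s$ and uniformly bounded. Hence their second derivatives tend to zero uniformly for $|s|\leq\rho/2$. For real $s$ in this range, we deduce that $\partial_s^2E(Q_n+sg_n)=2+o(1)$. In view of \eqref{EL},
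$$
\delta_n^2=E(Q_n+d_ng_n)=(1+o(1))\,d_n^2.
$$
This contradicts $d_n>n\delta_n$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Orbital stability}\label{S:OS}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Both stability theorems now follow from the conservation of the mass and of the eigenvalues.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Write $u(0)=Q+v$, where $Q$ is any $N$-lump with parameters $\vec k$. Conservation of mass gives $\|u(t)-Q\|\leq\|v\|+2\|Q\|$, and $\|Q\|$ depends only on $\vec k$. We may therefore assume that $\|v\|$ is small.

By Corollary~\ref{C:unif} and \eqref{EL}, the potential $u(0)$ has eigenvalues $\vec k'$ satisfying
$$
|\vec k'-\vec k|\lesssim\|v\|\qtq{and}M(u(0))-16\pi\sum\Im k_j'\lesssim\|v\|^2.
$$
By Proposition~\ref{P:cons}, $u(t)$ has the same eigenvalues, and it also has the same mass. Thus \eqref{deficit} gives
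$$
\inf_{\vec z}\|u(t)-Q_{\vec k',\vec z}\|\lesssim\|v\|.
$$
Lemma~\ref{L:Q} allows us to replace $\vec k'$ by $\vec k$. Taking the infimum over $Q$ yields \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:deg}]
Were the theorem false, there would be $\eps>0$, solutions $u_n$, times $t_n$, and $Q_n\in\M_{1/n}(\vec k)$ with
\begin{equation}\label{contra}
\|u_n(0)-Q_n\|\to0\qtq{and}\dist_{L^2}\bigl(u_n(t_n),\M_\eps(\vec k)\bigr)\geq\eps/2.
\end{equation}
By Proposition~\ref{P:CC}, a subsequence of $Q_n$ has a decomposition \eqref{mol}, and $u_n(0)$ has the same one. Lemma~\ref{L:dec} then shows that $u_n(0)$ is optimizing for $\vec k$. By conservation, so is $u_n(t_n)$. Along a further subsequence,
$$
u_n(t_n)-\sum_{i=1}^JU^i(\cdot-z_n^i)\to0,
$$
where the $U^i$ are optimizers whose eigenvalues partition $\vec k$.

By Theorem~\ref{T:char}, we may choose multi-lumps $Q^i$ with $\sum\|U^i-Q^i\|<\eps/4$ whose combined parameters $\vec k'$ satisfy $|\vec k'-\vec k|<\eps$. By Lemma~\ref{L:Q}, we may also arrange that the entries of $\vec k'$ are distinct.

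Lemma~\ref{L:dec} shows that $v_n=\sum Q^i(\cdot-z_n^i)$ is optimizing for $\vec k'$. Hence \eqref{deficit} and Lemma~\ref{L:Q} give $\inf_{\vec z}\|v_n-Q_{\vec k',\vec z}\|\to0$. This is incompatible with \eqref{contra}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Higher regularity}\label{S:E}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

As in \cite{KV}, we raise the regularity using conservation of energy. To keep the estimate linear, we first subtract from $H$ a function of the eigenvalues, chosen so that multi-lumps become critical points.

\begin{lemma}\label{L:H}
Every $N$-lump $Q=Q_{\vec k,\vec z}$ belongs to $\E$ and is a $C^1$ function of $(\vec k,\vec z)$ in that norm. Moreover,
\begin{equation}\label{H'}
\nabla H(Q)=96\pi\sum_j\Im\bigl[k_j^2\,\nabla\kappa_j(Q)\bigr].
\end{equation}
\end{lemma}

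\begin{proof}
The determinant in \eqref{Q} is a positive polynomial in $z$. Its part of top degree is a positive multiple of $\prod|\zeta_{k_j}|^2$, and its coefficients are smooth in the parameters. Thus the second derivatives of $\log\det A$ in $z$ lie in $S^{-2}$, together with their derivatives in the parameters. Up to a factor of two, these functions are $Q$, $\partial_x^{-1}Q_y$, and $\partial_x^{-2}Q_{yy}$. This proves the first claim and shows that
$$
\nabla H(Q)=-Q_{xx}+3\partial_x^{-2}Q_{yy}-3Q^2\in L^2.
$$

Put $\gamma_j=\zeta_{k_j}(z_j)$ and $\psi_j=(\zeta_{k_j}-\gamma_j)e_{k_j}$. In the notation of Section~\ref{S:Darboux},
$$
Q=-2h_x,\qtq{where}h=-\partial_x\log\det\Omega=\sum_{a,b}\bar\psi_a(\Omega^{-1})_{ab}\psi_b.
$$
Differentiating gives $\partial_{\gamma_j}h=-\bar\theta_j\tilde e_{k_j}$, where $\tilde e_{k_j}$ is the transform \eqref{tilde phi} of $e_{k_j}$. The functions $\tilde e_{k_j}$ and $\theta_j^\dagger$ are solutions of type $(k_j,-1)$ for $Q$ and $\check Q$, respectively. So by \eqref{grad},
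$$
\partial_{\gamma_j}h=a_j\nabla\kappa_j\qtq{and}\nabla\kappa_j=c_j\zeta_{k_j}^{-2}+S^{-3}
$$
for some nonzero constants $a_j$ and $c_j$. In particular, the $\nabla\kappa_j$ and their complex conjugates are linearly independent.

Translation in $x$ shifts all the $\gamma_j$ equally, so $Q=-2h_x=4\sum\Re(a_j\nabla\kappa_j)$. On the other hand, \eqref{EL} says that $Q=8\pi\sum\Im\nabla\kappa_j$. Therefore $a_j=-2\pi i$.

Under the motion described in Definition~\ref{D:lump}, we have $\dot\gamma_j=-12k_j^2$ and $Q_t=\partial_x\nabla H(Q)$. Hence
$$
\nabla H(Q)=-2h_t=48\sum_j\Re\bigl(k_j^2a_j\nabla\kappa_j\bigr),
$$
which is \eqref{H'}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:energy}]
Let $\Win$ and $\rho\leq1$ be as in Corollary~\ref{C:unif}. Consider the conserved quantity
$$
\mathcal H(u)=H(u)-32\pi\Im\sum_{\kappa\in\Win}\kappa^3,
$$
where the sum runs over the eigenvalues of $u$ in $\Win$, with multiplicity. By Lemma~\ref{L:H}, its gradient vanishes on $\M_\rho(\vec k)$. The parameters of this family form a connected set, so $\mathcal H$ is constant on it.

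Let $Q\in\M_\rho(\vec k)$ and $v\in\E$ with $\|v\|\leq\rho/2$. The bounds on the power sums that follow Corollary~\ref{C:unif} give
\begin{equation}\label{expand}
\mathcal H(Q+v)-\mathcal H(Q)=\int\tfrac12v_x^2+\tfrac32(\partial_x^{-1}v_y)^2-3Qv^2-v^3\,dz+O(\|v\|^2).
\end{equation}
To estimate the cubic terms, we use the anisotropic Gagliardo--Nirenberg inequality (see \cite{dBS,MST}) in the form
$$
\|v\|_{L^3}\lesssim\|v\|^{1/2}\|v\|_\E^{1/2}.
$$
As $M$ and $H$ are bounded on $\M_\rho(\vec k)$, it shows that $Q$ is uniformly bounded in $\E$, and so in $L^3$. By H\"older's and Young's inequalities, for any $\tau>0$,
$$
\Bigl|\int3Qv^2+v^3\,dz\Bigr|\lesssim\|v\|\,\|v\|_\E+\|v\|^{3/2}\|v\|_\E^{3/2}\leq\tau\|v\|_\E^2+C_\tau\|v\|^2.
$$

We apply \eqref{expand} at times $0$ and $t$ and use the conservation of $\mathcal H$. This yields
$$
\|u(t)-Q'\|_\E\lesssim\|u(0)-Q\|_\E+\|u(t)-Q'\|
$$
whenever $Q,Q'\in\M_\rho(\vec k)$ lie within $\rho/2$ in $L^2$ of $u(0)$ and $u(t)$, respectively. Theorems~\ref{T:main} and~\ref{T:deg} provide a suitable $Q'$ and the required bound on the last term.
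\end{proof}

\end{document}
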